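\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\tX}{\widetilde X}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dg}{\dim_\Gamma}
\newcommand{\tr}{\operatorname{tr}_\Gamma}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title{The signature of aspherical complex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Euler number and the signature of every aspherical compact complex surface satisfy the sharp inequality $e\geq 3|\sigma|$. We also prove that the signature is nonnegative when the fundamental group satisfies a quadratic isoperimetric inequality, and positive when the surface has the homotopy type of a closed negatively curved manifold.
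\end{abstract}
\maketitle

\section{Introduction}

In 2020, Edmonds \cite[Conjecture 4]{Edm} predicted a bound for the signature $\sigma$ of a closed aspherical $4$-manifold in terms of its Euler number $e$. For complex surfaces his prediction reads as follows.

\medskip
\noindent\textbf{Conjecture.} Every aspherical compact complex surface $X$ satisfies $e(X)\geq 3|\sigma(X)|$.
\medskip

\noindent This sharpens the Gromov--L\"uck inequality $e\geq|\sigma|$, which Johnson and Kotschick \cite{JK} proved for aspherical complex surfaces. The latter also follows from the Singer conjecture, whose four-dimensional case is announced in \cite{OAI}. For smooth manifolds no sharpening is possible: Capovilla \cite{Cap} has constructed aspherical $4$-manifolds with $e=\sigma>0$.

For surfaces of general type, $e\geq3\sigma$ is the Bogomolov--Miyaoka--Yau inequality. The other half, $e\geq-3\sigma$, means $c_1^2\geq c_2$, and it fails for many such surfaces. The best bound we know of in the aspherical case is due to Albanese, Di Cerbo and Lombardi \cite[Theorem 1.4]{ADL}. They proved $e\geq\frac95|\sigma|$, with the possible exception of surfaces of class VII. Their argument is tied to Reid's conjecture on surfaces with $K^2<4\chi(\cO)$, which in full strength yields the constant $2$.

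Our first result settles the conjecture.

\begin{theorem}\label{main}
Let $X$ be an aspherical compact complex surface. Then
\[
e(X)\geq 3|\sigma(X)|,\qquad\text{that is,}\qquad c_2(X)\leq c_1^2(X)\leq 3c_2(X).
\]
In particular, no surface of class $\mathrm{VII}$ with $b_2>0$ is aspherical.
\end{theorem}

\noindent Ball quotients show that the constant $3$ is optimal. We assume neither residual finiteness of $\pi_1(X)$ nor the global spherical shell conjecture.

The starting point is the method of Chen and Yang \cite{CY}, which builds on Gromov's K\"ahler hyperbolicity \cite{Gro91}. The homotopy type of $X$ supplies primitives of closed $2$-forms on the universal cover $\tX$, and $L^2$ index theory turns these into constraints on the canonical bundle. They use a primitive of the K\"ahler form. We use primitives of \emph{holomorphic} $2$-forms on $\tX$, and the index theorem for a square root of the canonical bundle. The K\"ahler form alone cannot give Theorem \ref{main} (see Example \ref{ex}).

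\medskip
The authors of \cite[Section 2]{ADL} also raise the question whether an aspherical surface of general type can have negative signature. Zheng \cite{Zhe} excluded this in the presence of a \emph{K\"ahler} metric of nonpositive sectional curvature. Our second result needs only the homotopy type.

\begin{theorem}\label{second}
Let $X$ be a compact complex surface.
\begin{enumerate}
\item If $X$ is aspherical and the Dehn function of $\pi_1(X)$ is at most quadratic, then $\sigma(X)\geq0$. This applies whenever $X$ is homotopy equivalent to a closed manifold of nonpositive sectional curvature.
\item If $X$ is homotopy equivalent to a closed manifold of negative sectional curvature, then $\sigma(X)>0$.
\end{enumerate}
\end{theorem}

\noindent Products of curves show that (1) is sharp. We do not answer the question of \cite{ADL} for all fundamental groups, and we do not know whether $e=-3\sigma>0$ can occur in Theorem \ref{main}.

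\section{Background material}

From now on $X$ is an aspherical compact complex surface with a Hermitian metric. We write $\Gamma=\pi_1(X)$, an infinite group, and fix a relatively compact fundamental domain $\cF\subset\tX$. Recall that
\begin{equation}\label{numbers}
K_X^2=2e+3\sigma,\qquad \chi(\cO_X)=\tfrac14(e+\sigma).
\end{equation}

\subsection{Half-canonical forms and their dimension}
Let $K$ be the canonical bundle of $\tX$. Since $H^1(\tX,\Z/2)=H^2(\tX,\Z/2)=0$, there is a holomorphic line bundle $S$ with $S^2=K$, and each $\gamma\in\Gamma$ lifts, uniquely up to sign, to an isometry of $S$ inducing the natural map on $K$.

Suppose that $E$ is the product of a power of $S$ and a line bundle pulled back from $X$. We denote by $H(E)$ the Hilbert space of $L^2$ holomorphic sections of $E$, and put
\[
V=H(S),\qquad W=H(K).
\]
By the mean value inequality, the elements of $H(E)$ satisfy $\|s\|_\infty\leq C\|s\|_2$ and tend to zero at infinity. Hence multiplication $H(E)\times H(E')\to H(E\otimes E')$ is continuous. Its values are also in $L^1$.

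We need von Neumann dimensions with a random parameter. Let $\Gamma$ act on a standard probability space $\Omega$, preserving the measure, and let $\E$ denote expectation. A measurable, uniformly bounded family $T=(T_\xi)_{\xi\in\Omega}$ of operators on $L^2$ sections over $\tX$ is \emph{covariant} if $T_{\gamma\xi}=U_{\gamma,\xi}T_\xi U_{\gamma,\xi}^{-1}$. Here $U_{\gamma,\xi}$ is the unitary operator given by a lift of $\gamma$ to the bundle; scalar factors in it play no role. For $T\geq0$ set
\[
\tr T=\E\operatorname{Tr}(1_{\cF}T_\xi1_{\cF}).
\]
For any covariant $T$, invariance of the measure gives
\[
\tr T^*T=\sum_\gamma\E\|1_{\gamma\cF}T_\xi1_{\cF}\|_{HS}^2=\tr TT^*.
\]
Thus $\tr$ is a faithful normal trace on the von Neumann algebra of covariant families.

\begin{definition}
The dimension $\dg$ of a covariant family of closed subspaces is the trace of its orthogonal projection.
\end{definition}

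The same definitions apply to $\ell^2$ sections over a covariant random discrete subset of $\tX$, and to direct sums. The dimension has its usual properties (see \cite{Con}, \cite[Chapter 1]{Luc}). It is continuous along monotone sequences of subspaces of a finite-dimensional family. For a covariant map, the dimensions of the kernel and of the closure of the image add up to the dimension of the source.

The space $H(E)$ is a constant family. Its dimension is $\int_{\cF}b<\infty$, where the \emph{Bergman density} $b=\sum|s_i|^2$ is formed from an orthonormal basis and is $\Gamma$-invariant.

\begin{lemma}\label{dimW}
If $X$ is K\"ahler, then $\dg W=\chi(\cO_X)$.
\end{lemma}

\begin{proof}
A K\"ahler group with $b_1^{(2)}\neq0$ is commensurable with a surface group \cite{Gro89}. This is impossible for a closed aspherical $4$-manifold (see \cite[Section 4]{ADL}). So $h^{0,0}_{(2)}=h^{0,1}_{(2)}=0$, and Atiyah's theorem \cite{Ati} gives $\chi(\cO_X)=h^{0,2}_{(2)}=\dg W$.
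\end{proof}

\subsection{Twisting by a primitive}
Let $F_\xi$ be a covariant family of closed real $2$-forms on $\tX$, bounded with all derivatives, uniformly in $\xi$. Let $\theta_\xi$ be real primitives depending measurably on $\xi$. They need not be bounded. On $S$-valued $(0,*)$-forms put
\[
\db_\theta=\db+i\theta^{0,1}\wedge,\qquad D_\theta=\db_\theta+\db_\theta^*.
\]
The operator $D_\theta$ is essentially self-adjoint, since $\tX$ is complete. Let $D_\theta^+$ and $D_\theta^-$ be its restrictions to even and odd forms.

The form $\gamma^*\theta_{\gamma\xi}-\theta_\xi$ is closed, hence exact. After composing the lift of $\gamma$ with the corresponding gauge transformation, the family $D_\theta$ becomes covariant. On every ball of a small fixed radius, $\theta_\xi$ is gauge equivalent to a form with uniformly bounded derivatives. Therefore elliptic estimates and short-time heat expansions hold uniformly.

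The following is Atiyah's $L^2$ index theorem, with the twist used by Gromov \cite[Section 2]{Gro91} and a measured parameter as in Connes \cite{Con}.

\begin{theorem}\label{index}
If the metric is K\"ahler, or if $\theta=0$, then
\[
\dg\ker D_\theta^+-\dg\ker D_\theta^-=-\frac{\sigma(X)}8+\frac1{8\pi^2}\,\E\int_{\cF}F\wedge F.
\]
\end{theorem}

\begin{proof}
By the polar decomposition of $D_\theta^+$, the left side equals $\tr e^{-tD_\theta^-D_\theta^+}-\tr e^{-tD_\theta^+D_\theta^-}$ for every $t>0$. Let $t\to0$. In the K\"ahler case $\sqrt2D_\theta$ is the spin Dirac operator twisted by $d+i\theta$, and the local index theorem gives the formula.

If $\theta=0$, the constant term of the expansion is the local index density of $K^m$, which is a polynomial in $m$, evaluated at $m=\frac12$. Its integral over $X$ is $\chi(\cO_X)+\frac12m(m-1)K_X^2$ for integers $m$, hence for all $m$. Now use \eqref{numbers}.
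\end{proof}

We write an even form as a pair $(s,v)$, with $s$ of type $(0,0)$ and $v$ of type $(0,2)$. Let $V_\theta$ be the space of $L^2$ sections of $S$ annihilated by $\db_\theta$. The conjugate-linear Hodge star sends $v$ to a section $u$ of $K\otimes S^{-1}=S$, and $\db_\theta^*v=0$ if and only if $u\in V_{-\theta}$. The next identity is familiar from Seiberg--Witten theory on K\"ahler surfaces \cite{Wit}.

\begin{lemma}\label{identity}
If $(s,v)\in\ker D_\theta^+$, then
\[
\langle iF^{0,2}s,v\rangle=-\|\db_\theta s\|^2.
\]
If $F$ has type $(1,1)$, it follows that $\ker D_\theta^+\cong V_\theta\oplus\overline{V_{-\theta}}$.
\end{lemma}

\begin{proof}
We have $\db_\theta s=-\db_\theta^*v$, and this form is in $L^2$ by the elliptic estimates. Since $\db_\theta^2=iF^{0,2}$ and $\tX$ is complete, integration by parts gives $\langle iF^{0,2}s,v\rangle=\langle\db_\theta s,\db_\theta^*v\rangle=-\|\db_\theta s\|^2$.
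\end{proof}

Taking $\theta=0$ in the last two statements, we obtain
\begin{equation}\label{weak}
-\sigma(X)/8\leq2\dg V.
\end{equation}

\section{The proof of Theorem \ref{main}}

The main work is to remove the factor $2$ from \eqref{weak} and to bound $\dg V$ from above.

\begin{theorem}\label{general}
Let $X$ be an aspherical projective surface. Then
\[
-\frac{\sigma(X)}8\ \leq\ \dg V\ \leq\ \frac14\dg W.
\]
\end{theorem}

In the proof we use a K\"ahler metric $\omega$. By \eqref{weak} we may assume that $V\neq0$.

\subsection{The lower bound}

\begin{lemma}\label{nondeg}
There is a covariant, uniformly bounded family $\tau_\xi$ of holomorphic $2$-forms on $\tX$ such that the symmetric bilinear form
\[
B_\xi(s,u)=\int_{\tX}su\wedge\bar\tau_\xi
\]
on $V$ has zero radical for almost every $\xi$.
\end{lemma}

\begin{proof}
Let $(s_j)$ be a dense sequence in the unit sphere of $V$. Give $\Omega=[0,1]^{\N\times\Gamma}$ the product Lebesgue measure and the shift action, and set
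\[
\tau_\xi=\sum_{j,\gamma}2^{-j}\xi_{j,\gamma}\,\gamma_*(s_j^2).
\]
The mean value inequality gives $\sum_\gamma|\gamma_*(s_j^2)|\leq C\|s_j\|_2^2$, with locally uniform convergence. So $\tau_\xi$ is holomorphic, uniformly bounded and covariant.

Fix $j$, and fix all coordinates of $\xi$ except $t=\xi_{j,1}$. Then $B_\xi=B'+tB''$, where $B''(s,u)=2^{-j}\int su\wedge\overline{s_j^2}$. Suppose that for uncountably many $t$ the radical of $B'+tB''$ contains a vector $u_t$ with $B''(u_t,u_t)\neq0$. By symmetry,
\[
(t-t')B''(u_t,u_{t'})=0.
\]
Since $V$ is separable, some $u_t$ is a limit of vectors $u_{t'}$ with $t'\neq t$. Then $B''(u_t,u_t)=0$, a contradiction.

The projection onto the radical is a Borel function of $\xi$, so Fubini's theorem applies. Almost surely, every $u$ in the radical of $B_\xi$ has $u^2$ orthogonal in $W$ to all the $s_j^2$. By density $u^2$ is orthogonal to itself, and $u=0$.
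\end{proof}

\begin{proof}[Proof of the first inequality in Theorem \ref{general}]
Let $Q=Q_\xi$ be the self-adjoint bundle endomorphism of even forms defined by
\[
\langle Q(s,v),(s,v)\rangle=2\operatorname{Re}\langle\bar\tau_\xi s,v\rangle.
\]
After scaling $\tau_\xi$ by a constant we have $\|Q\|\leq1$. Let $\Pi$ be the projection onto $\ker D_0^+\cong V\oplus\overline V$, and put $Q_0=\Pi Q\Pi$.

On $V\oplus\overline V$ the operator $Q_0$ is off-diagonal, with entries given by $B_\xi$ and its adjoint. By Lemma \ref{nondeg} it is almost surely injective there. The involution $(s,v)\mapsto(s,-v)$ conjugates $Q_0$ to $-Q_0$. So the positive and negative spectral subspaces of $Q_0$ both have dimension $\dg V$, and
\begin{equation}\label{half}
\tr 1_{[1,2]}(\Pi-Q_0)=\dg V.
\end{equation}

Now we use asphericity. The real form $F_\xi=i(\tau_\xi-\bar\tau_\xi)$ is closed, and a fixed smooth contraction of $\tX$ provides a primitive $\theta_\xi$. On each compact set, $\theta_\xi$ and its derivatives are bounded uniformly in $\xi$. For $0<\eps\leq1$ write $D_\eps=D_{\eps\theta}$. We have $iF^{0,2}=\bar\tau$ and $F\wedge F=2\tau\wedge\bar\tau\geq0$. Theorem \ref{index} and Lemma \ref{identity} give
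\begin{equation}\label{neg}
\dg\ker D_\eps^+\geq-\sigma(X)/8,\qquad \langle Q\psi,\psi\rangle\leq0\quad\text{for }\psi\in\ker D_\eps^+.
\end{equation}

Since $\theta$ may be unbounded, $D_\eps$ need not be close to $D_0$ in norm. We pass to the limit through heat operators. For $t\geq1$ let
\[
A=A_{\eps,t}=e^{-tD_\eps^-D_\eps^+},\qquad T=T_{\eps,t}=A(1-Q)A.
\]
Then $0\leq T\leq2$. By \eqref{neg}, $\langle T\psi,\psi\rangle\geq\|\psi\|^2$ on $\ker D_\eps^+$, so the projection $1_{[1,2]}(T)$ is injective on this kernel. Let $f\geq0$ be a continuous function on $[0,2]$ which vanishes near $0$ and equals $1$ on $[1,2]$. We conclude that
\begin{equation}\label{trace}
-\sigma(X)/8\leq\tr f(T_{\eps,t}).
\end{equation}

Fix $\xi$. As $\eps\to0$, $D_\eps$ tends to $D_0$ on compactly supported smooth forms, which are a common core. Hence $A_{\eps,t}\to A_{0,t}$ strongly. Also $A_{0,t}\to\Pi$ strongly as $t\to\infty$. In this iterated limit $f(T)$ therefore tends strongly to $f(\Pi-Q_0)$.

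Writing $f(x)=x^2g(x)$, we see that $f(T)=AGA$ with $G$ bounded independently of $\eps,t,\xi$. For each $m$ the operators $D_\eps^mA$ are uniformly bounded too. Elliptic estimates then bound the Schwartz kernel of $f(T)$ in $C^1$ near $\overline{\cF}\times\overline{\cF}$, uniformly in $\eps,t,\xi$. By Arzel\`a--Ascoli the kernels converge uniformly there, and dominated convergence yields
\[
\lim_{t\to\infty}\lim_{\eps\to0}\tr f(T_{\eps,t})=\tr f(\Pi-Q_0).
\]
Let $f$ decrease to $1_{[1,2]}$. Then \eqref{trace} and \eqref{half} give $-\sigma(X)/8\leq\dg V$.
\end{proof}

\subsection{The upper bound}
The second inequality is of Brunn--Minkowski type. We count leading monomials, as in the theory of Okounkov bodies \cite{LM}, but along a sparse random set rather than at one point. The first lemma is in the spirit of Koll\'ar \cite{Kol} and Takayama \cite{Tak}.

\begin{lemma}\label{jets}
There is a line bundle $L$ on $X$ such that $H(L)$ generates jets of every order at every point of $\tX$.
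\end{lemma}

\begin{proof}
The K\"ahler form is exact on $\tX$, so $\tX$ contains no compact curve. By H\"ormander's estimate on complete K\"ahler manifolds \cite{Dem}, $H(M)$ has no base points when $M$ is sufficiently ample. Its Bergman density $b$ is then smooth, positive and $\Gamma$-invariant.

Fix $x\in\tX$ and $k\geq2$. Let $b_k$ be the Bergman density of the subspace of sections vanishing to order at least $k$ at $x$. This subspace has finite codimension, so $b-b_k\to0$ at infinity. The zero set of $b_k$ is thus a compact analytic set, and hence finite.

The function $\psi=\log(b_k/b)\leq0$ is locally bounded on a punctured neighbourhood of $x$, and $\psi\leq2k\log|z|+O(1)$ in coordinates centred at $x$. Moreover,
\[
i\partial\db\psi\geq-i\Theta(M)-i\partial\db\log b\geq-C\omega,
\]
with $C$ independent of $x$ and $k$. Choose $L$ with $i\Theta(L\otimes K_X^{-1})\geq(C+1)\omega$.

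Given a local holomorphic section $t$ of $L$ near $x$, take a cutoff $\chi$ with small support, equal to $1$ near $x$. Solve $\db u=\db(\chi t)$ with $\int|u|^2e^{-\psi}<\infty$. Then $\chi t-u\in H(L)$, and $u$ vanishes to order at least $k-1$ at $x$.
\end{proof}

Choose a small coordinate ball $\Delta$ with closure in the interior of $\cF$, and transport its coordinates to all translates. Fix $0<\delta<1$. Independently for all $\gamma\in\Gamma$, choose a uniformly distributed point $y_\gamma\in\Delta$, and retain $\gamma y_\gamma$ with probability $\delta$. Let $P\subset\tX$ be the set of retained points. The underlying action of $\Gamma$ is a Bernoulli shift, so it is ergodic. We have $\dg\ell^2(P,E)=\delta$.

Order $\N^2=\{0,1,\dots\}^2$ first by total degree $|a|$ and then lexicographically. For $p\in P$ let $\nu_p(s)\in\N^2$ be the exponent of the lowest Taylor monomial of $s$ at $p$. Put
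\[
H(E)_a=\{s\in H(E):\nu_p(s)\geq a\text{ for all }p\in P\}.
\]
By the Cauchy estimates, the coefficient of $z^a$ defines a bounded covariant map $H(E)_a\to\ell^2(P,E)$. Its kernel is the next step of the filtration. Let $G_a(E)$ be the closure of its image, and let $d_E(a)=\dg G_a(E)\leq\delta$. Since $\bigcap_aH(E)_a=0$ almost surely,
\begin{equation}\label{sum}
\sum_{a\in\N^2}d_E(a)=\dg H(E).
\end{equation}
We say that $a$ \emph{occurs for $E$ at $p$} if some $s\in H(E)_a$ has $\nu_p(s)=a$. Equivalently, the projection onto $G_a(E)$ has a nonzero diagonal entry at $p$.

\begin{lemma}\label{product}
Suppose that, almost surely, $b$ occurs for $E'$ at every point where $a$ occurs for $E$. Then $d_{E\otimes E'}(a+b)\geq d_E(a)$.
\end{lemma}

\begin{proof}
Let $\Pi_1,\Pi_2$ be the projections onto $G_a(E)$ and $G_b(E')$, and let $(e_i),(f_j)$ be orthonormal bases of these spaces. The pointwise products $e_if_j$ belong to $G=G_{a+b}(E\otimes E')$. Hence the entrywise product of matrices
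\[
\Pi_1\circ\Pi_2=\sum_{i,j}\langle\,\cdot\,,e_if_j\rangle\,e_if_j
\]
has range in $G$. By Schur's product theorem, $0\leq\Pi_1\circ\Pi_2\leq1\circ\Pi_2$, and $1\circ\Pi_2$ is the diagonal part of $\Pi_2$.

Let $w_N$ be multiplication by $\min\{N,\Pi_2(p,p)^{-1/2}\}$, and put $R_N=w_N(\Pi_1\circ\Pi_2)w_N$. Then $0\leq R_N\leq1$ and the range of $R_N$ lies in $w_NG$. So $\tr R_N\leq\dg G$. By hypothesis the diagonal entries of $R_N$ increase to those of $\Pi_1$ as $N\to\infty$. Thus $\tr R_N\to d_E(a)$.
\end{proof}

The next argument is differentiation at a general point, as in \cite{EKL}.

\begin{lemma}\label{down}
Almost surely, if $a$ occurs for $E$ at $p$, and if $b$ and $a-b$ lie in $\N^2$, then $b$ occurs for $E$ at $p$.
\end{lemma}

\begin{proof}
Write $p=\gamma y$ and fix all the random data except $y=y_\gamma$. Let $U$ consist of the sections in $H(E)$ with $\nu_q\geq a$ for all $q\in P\setminus\{p\}$. It does not depend on $y$. We regard it as a space of holomorphic functions on $\Delta$.

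An exponent $c$ lies in $\nu_p(U)$ exactly when the functional $s\mapsto\partial^cs(y)$ on $U$ is not a combination of those with smaller exponent. Outside a proper analytic subset of $\Delta$, the finitely many systems $\{\partial^{c'}\}_{c'\leq c}$ with $c\leq a$ have locally constant rank. Let $y$ lie outside this subset, and suppose that $b\notin\nu_p(U)$. By Cramer's rule there are holomorphic functions $g_c$ near $y$ such that
\[
\partial^bs=\sum_{c<b}g_c\,\partial^cs\qquad\text{for all }s\in U.
\]
Applying $\partial^{a-b}$ shows that $a\notin\nu_p(U)$, so $a$ does not occur at $p$. Since $U\cap\{\nu_p\geq b\}\subset H(E)_b$, the lemma follows.
\end{proof}

\begin{proof}[Proof of the second inequality in Theorem \ref{general}]
Let $a=(a_1,a_2)$ with $a_1,a_2\geq1$, and let $c\in\{0,1\}^2$. Lemmas \ref{product} and \ref{down}, with $b=a-c$, give $d_K(2a-c)\geq d_S(a)$. The map $(a,c)\mapsto2a-c$ is injective. Hence \eqref{sum} gives
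\begin{equation}\label{interior}
\dg W\geq4\sum_{a_1,a_2\geq1}d_S(a).
\end{equation}

It remains to show that the two axes contribute little to $\dg V$. Fix $k\geq1$, and choose $\delta$ with $\delta k(k+1)/2<\dg V$. The sections in $V$ vanishing to order at least $k$ along $P$ form a space of positive dimension. By ergodicity it is almost surely nonzero.

Consider a point $p=\gamma y_\gamma$ of $P$. For almost every choice of the data other than $y_\gamma$, there is a nonzero $s_0\in V$ vanishing to order at least $k$ along $P\setminus\{p\}$. For almost every $y_\gamma$ we have $s_0(p)\neq0$. Multiplying $s_0$ by the sections from Lemma \ref{jets}, we find that almost surely every $b$ with $|b|<k$ occurs for $S\otimes L$ at every point of $P$.

Apply Lemma \ref{product} with $a=(j,0)$ and $b=(0,l)$, where $0\leq l<k$. The sums $a+b$ are distinct, so
\[
k\sum_{j\geq0}d_S(j,0)\leq\dg H(K\otimes L).
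\]
The same bound holds for the other axis. By \eqref{sum} and \eqref{interior},
\[
\dg W\geq4\dg V-\frac8k\dg H(K\otimes L).
\]
The bundle $L$ does not depend on $k$, so we may let $k\to\infty$.
\end{proof}

\medskip
\noindent\emph{The proof of Theorem \ref{main}.}
By \cite[Theorem 1.4]{ADL}, which rests on the Enriques--Kodaira classification, there are three possibilities: $X$ is of general type; or $e=\sigma=0$; or $X$ is of class VII with $e=-\sigma=b_2>0$.

In the first case $X$ is projective. Theorem \ref{general}, Lemma \ref{dimW} and \eqref{numbers} give
\[
-\frac\sigma8\leq\frac{\chi(\cO_X)}4=\frac{e+\sigma}{16},
\]
that is, $e\geq-3\sigma$. The Bogomolov--Miyaoka--Yau inequality gives $e\geq3\sigma$.

We exclude the third case by Poincar\'e series, as in \cite{Gro91,Kol}. If $\sigma<0$, then \eqref{weak} provides a nonzero $s\in V$. The form $\tau=s^2$ is bounded and integrable, so $\sum_\gamma(\gamma^*\tau)^m$ defines a section of $K_X^m$ for each $m\geq1$. Choose $x$ with $\tau(x)\neq0$, and trivialize $K_x$. The numbers $c_\gamma=(\gamma^*\tau)(x)$ form a nonzero summable family. The meromorphic function $\sum_\gamma c_\gamma z/(1-c_\gamma z)$ has a pole, so one of its Taylor coefficients $\sum_\gamma c_\gamma^m$ is nonzero. Hence $\kappa(X)\geq0$, and $X$ is not of class VII. \qed

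\section{Surfaces homotopic to nonpositively curved manifolds}

If the Dehn function of $\Gamma$ is at most quadratic, then every Lipschitz loop of length $\ell$ in $\tX$ bounds a Lipschitz disc of area at most $C(1+\ell)^2$. Fundamental groups of closed nonpositively curved manifolds satisfy this hypothesis. See \cite{Bri} for both facts.

We first prove a vanishing theorem which contains Theorem \ref{second}(1). Its cutoff argument goes back to Cao--Xavier \cite{CX} and Jost--Zuo \cite{JZ}. Closely related vanishing results are due to Mineyev \cite{Min}, for the $\ell^1$-homology of combable groups, and to Huang and Yu \cite{HY}, for integrable harmonic forms in nonpositive curvature.

\begin{theorem}\label{L1}
Let $X$ be an aspherical compact complex surface whose fundamental group has at most quadratic Dehn function. Then $\tX$ carries no nonzero integrable holomorphic $2$-form. In particular $V=0$.
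\end{theorem}

\begin{proof}
Let $\tau$ be such a form. Then $\varphi=\operatorname{Re}\tau$ is closed, bounded and integrable, and $\varphi\wedge\varphi=\frac12\tau\wedge\bar\tau$. Let $\beta$ be any smooth primitive of $\varphi$. By Stokes' theorem, its integral over a loop of length $\ell$ is at most $C(1+\ell)^2$ in absolute value.

Let $B_R$ be the ball of radius $R\geq1$ about a fixed point $o$, and let $c$ be a path of length $\ell$ in $B_{2R}$. Cut $c$ into at most $1+\ell/R$ arcs of length at most $R$, and join their endpoints to $o$ by minimizing geodesics. The resulting loops have length at most $5R$. Summing over them gives
\begin{equation}\label{path}
\Big|\int_c\beta\Big|\leq CR\ell+C_R,
\end{equation}
where $C$ is independent of $R$, and neither constant depends on $c$.

Take a cutoff $0\leq\chi\leq1$ supported in $B_{2R}$, with $\chi=1$ on $B_R$ and $|d\chi|\leq2/R$. Write the closed form $d\chi\wedge\varphi$ as $\iota_Z\,d\vol$. The vector field $Z$ has compact support in $B_{2R}$, and its flow $\Phi_t$ preserves volume. Therefore
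\[
\int\beta(Z)\,d\vol=\frac1T\int_{\operatorname{supp}Z}\int_0^T\beta(Z)(\Phi_tx)\,dt\,d\vol(x).
\]
Apply \eqref{path} to each trajectory and let $T\to\infty$. We get $|\int\beta(Z)\,d\vol|\leq CR\int|Z|\,d\vol$. Hence
\[
\int\chi\,\varphi\wedge\varphi=\Big|\int\beta\wedge d\chi\wedge\varphi\Big|\leq C'\int_{\tX\setminus B_R}|\varphi|\,d\vol.
\]
The right side tends to $0$ as $R\to\infty$, so $\tau=0$. For the last assertion, take $\tau=s^2$ with $s\in V$.
\end{proof}

Now let $(X,\omega)$ be a K\"ahler surface homotopy equivalent to a closed manifold $Y$ with $\sec\leq-1$. By \cite[Section 3]{CY}, $\omega=d\theta$ on $\tX$ with $\theta$ real and bounded. Put $V_\eps=V_{\eps\theta}$ for $\eps\in\mathbb R$. For strict positivity of the signature we need a quantitative form of Theorem \ref{L1}.

\begin{theorem}\label{small}
In this situation, $\dg V_\eps=o(\eps^2)$ as $\eps\to0$.
\end{theorem}

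\begin{proof}
Give $L^2(\tX,K)$ the inner product $\int\tau\wedge\bar\tau'$, and let $\Pi_W$ be the projection onto $W$. For an orthonormal basis $(\tau_j)$ of $W$, the Bergman kernel $k(x)=\sum_j\bar\tau_j(x)\otimes\tau_j$ is a closed $2$-form with values in $L^2(\tX,K)$. For $(2,0)$-forms $\tau\in L^1\cap L^2$ it satisfies $\Pi_W\tau=\int\tau\wedge k$.

Call a form $\alpha$ with values in $L^2(\tX,K)$ \emph{concentrated} if it is bounded and
\[
\sup_x\big\|1_{\tX\setminus B(x,R)}\,\alpha(x)\big\|\longrightarrow0\qquad\text{as }R\to\infty.
\]
The form $k$ is concentrated, because it is continuous and equivariant and $X$ is compact.

We claim that $k$ has a concentrated primitive. Let $f:\tX\to\widetilde Y$ and $g:\widetilde Y\to\tX$ be lifts of smooth homotopy inverses, chosen so that $gf$ is equivariantly homotopic to the identity. Then $k=f^*g^*k+d\beta_1$, where $\beta_1(x)$ is an integral of values of $k$, with bounded weights, along a path of bounded length from $x$.

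On $\widetilde Y$, the radial homotopy formula of \cite[Lemma 3.2]{CY} gives $g^*k=d\beta_2$. Here $\beta_2(y)$ is an integral of values of $g^*k$ along the geodesic, of length $\rho$ say, from $y$ to a base point. By the comparison theorem, the value at distance $r$ from $y$ has weight at most $\sinh(\rho-r)/\sinh\rho\leq e^{-r}$. Thus $(f^*\beta_2)(x)$ is an integral of values of $k$ at distance at most $C(1+r)$ from $x$, with weights at most $Ce^{-r}$. So $\beta=\beta_1+f^*\beta_2$ is concentrated, and $d\beta=k$.

Let $s,u\in V_\eps$. These sections are bounded, so the $(2,0)$-form $su$ lies in $L^1\cap L^2$. It satisfies $d(su)=\db(su)=-2i\eps\,\theta\wedge su$. Since $\omega$ has a bounded primitive, the Laplacian of $\tX$ has a spectral gap on the orthogonal complement of the harmonic forms \cite[Theorem 1.4.A]{Gro91}. Hence $\|su-\Pi_W(su)\|\leq C|\eps|\,\|su\|$. For small $|\eps|$, the $L^1$ Stokes theorem now gives
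\begin{equation}\label{stokes}
\|su\|\leq2\|\Pi_W(su)\|=2\Big\|\int su\wedge d\beta\Big\|=4|\eps|\,\Big\|\int\theta\wedge su\wedge\beta\Big\|.
\end{equation}

Write $\beta=\beta'+\beta''$ with $\beta'(x)=1_{B(x,R)}\beta(x)$, and put $\eta_R=\sup_x\|\beta''(x)\|$. Then $\eta_R\to0$ as $R\to\infty$. The values $\beta'(x)$ and $\beta'(x')$ are orthogonal when $d(x,x')>2R$, so
\[
\Big\|\int\theta\wedge su\wedge\beta'\Big\|^2\leq C_R\|su\|^2.
\]
If $|\eps|$ is small in terms of $R$, this part can be absorbed into the left side of \eqref{stokes}. What remains is
\[
\|su\|\leq8|\eps|\,\Big\|\int\theta\wedge su\wedge\beta''\Big\|.
\]

For fixed $s$, the integral operator $u\mapsto\int\theta\wedge su\wedge\beta''$ has Hilbert--Schmidt norm at most $C\eta_R\|s\|$. Square the last inequality and sum over an orthonormal basis of sections $u\in V_\eps$. If $b_\eps$ is the Bergman density of $V_\eps$, we obtain
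\[
\int_{\tX}b_\eps|s|^2\leq C\eps^2\eta_R^2\|s\|^2\qquad\text{for all }s\in V_\eps,
\]
with $C$ independent of $R$ and $\eps$. In other words, $\Pi_\eps b_\eps\Pi_\eps\leq C\eps^2\eta_R^2\Pi_\eps$, where $\Pi_\eps$ is the projection onto $V_\eps$. Taking traces gives $\int_{\cF}b_\eps^2\leq C\eps^2\eta_R^2\int_{\cF}b_\eps$. By the Cauchy--Schwarz inequality,
\[
\dg V_\eps=\int_{\cF}b_\eps\leq C\vol(X)\,\eta_R^2\,\eps^2.
\]
Since $R$ is arbitrary, the theorem follows.
\end{proof}

\noindent\emph{The proof of Theorem \ref{second}.}
Part (1) follows from Theorem \ref{L1} and \eqref{weak}.

For part (2), a closed negatively curved $4$-manifold has positive Euler number \cite{Che}. By the three cases listed in the proof of Theorem \ref{main}, $X$ is then of general type, and hence K\"ahler. By (1) we have $\sigma(X)\geq0$. If $\sigma(X)=0$, then Theorem \ref{index} and Lemma \ref{identity}, applied to $F=\eps\omega$, give
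\[
\dg V_\eps+\dg V_{-\eps}\geq\frac{\eps^2}{8\pi^2}\int_X\omega^2.
\]
This contradicts Theorem \ref{small}. \qed

\medskip
A minimal surface of general type with $c_1^2>c_2$ has big cotangent bundle, by Bogomolov \cite{Bog}, and contains no Zariski dense entire curve, by McQuillan \cite{McQ}. Aspherical surfaces are minimal, and $\sigma\geq0$ means $c_1^2\geq2c_2$. We deduce the following.

\begin{corollary}
Let $X$ be an aspherical surface of general type whose fundamental group has at most quadratic Dehn function. Then $\Omega^1_X$ is big, and every entire curve in $X$ is algebraically degenerate.
\end{corollary}

Finally, asphericity cannot be replaced by K\"ahler hyperbolicity in our results.

\begin{example}\label{ex}
Let $Y$ be a compact two-dimensional ball quotient, and let $X_m\to Y$ be a double cover branched along a smooth curve in $|2mK_Y|$. A K\"ahler class pulls back to a K\"ahler class under a finite map, so $X_m$ is K\"ahler hyperbolic. We have
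\[
K_{X_m}^2=2(m+1)^2K_Y^2,\qquad\chi(\cO_{X_m})=2\chi(\cO_Y)+\tfrac12m(m+1)K_Y^2.
\]
By \eqref{numbers}, $\sigma(X_m)/e(X_m)\to-\frac12$ as $m\to\infty$.
\end{example}

\begin{thebibliography}{Gro91}

\bibitem[ADL]{ADL} M. Albanese, L. F. Di Cerbo and L. Lombardi, \emph{Aspherical complex surfaces, the Singer conjecture, and Gromov--L\"uck inequality $\chi\geq|\sigma|$}, arXiv:2311.10226.

\bibitem[Ati]{Ati} M. F. Atiyah, \emph{Elliptic operators, discrete groups and von Neumann algebras}, Ast\'erisque 32--33 (1976).

\bibitem[Bog]{Bog} F. A. Bogomolov, \emph{Families of curves on a surface of general type}, Dokl. Akad. Nauk SSSR 236 (1977).

\bibitem[Bri]{Bri} M. R. Bridson, \emph{The geometry of the word problem}, in: Invitations to Geometry and Topology, Oxford Univ. Press, 2002.

\bibitem[CX]{CX} J. Cao and F. Xavier, \emph{K\"ahler parabolicity and the Euler number of compact manifolds of non-positive sectional curvature}, Math. Ann. 319 (2001).

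\bibitem[Cap]{Cap} P. Capovilla, \emph{Aspherical 4-manifolds with positive Euler characteristic and their geography}, arXiv:2511.15577.

\bibitem[CY]{CY} B.-L. Chen and X. Yang, \emph{Compact K\"ahler manifolds homotopic to negatively curved Riemannian manifolds}, Math. Ann. 370 (2018).

\bibitem[Che]{Che} S.-S. Chern, \emph{On curvature and characteristic classes of a Riemann manifold}, Abh. Math. Sem. Univ. Hamburg 20 (1955).

\bibitem[Con]{Con} A. Connes, \emph{Sur la th\'eorie non commutative de l'int\'egration}, Lecture Notes in Math. 725, Springer, 1979.

\bibitem[Dem]{Dem} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).

\bibitem[Edm]{Edm} A. L. Edmonds, \emph{Aspherical 4-manifolds of odd Euler characteristic}, Proc. Amer. Math. Soc. 148 (2020).

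\bibitem[EKL]{EKL} L. Ein, O. K\"uchle and R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).

\bibitem[Gro89]{Gro89} M. Gromov, \emph{Sur le groupe fondamental d'une vari\'et\'e k\"ahl\'erienne}, C. R. Acad. Sci. Paris 308 (1989).

\bibitem[Gro91]{Gro91} M. Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. 33 (1991).

\bibitem[HY]{HY} T. Huang and W. Yu, \emph{$L^1$-integrability of $L^2$-harmonic forms and the Hopf conjecture}, arXiv:2607.13917.

\bibitem[JK]{JK} F. E. A. Johnson and D. Kotschick, \emph{On the signature and Euler characteristic of certain four-manifolds}, Math. Proc. Cambridge Philos. Soc. 114 (1993).

\bibitem[JZ]{JZ} J. Jost and K. Zuo, \emph{Vanishing theorems for $L^2$-cohomology on infinite coverings of compact K\"ahler manifolds and applications in algebraic geometry}, Comm. Anal. Geom. 8 (2000).

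\bibitem[Kol]{Kol} J. Koll\'ar, \emph{Shafarevich Maps and Automorphic Forms}, Princeton Univ. Press, 1995.

\bibitem[LM]{LM} R. Lazarsfeld and M. Musta\c{t}\u{a}, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem[L\"uc]{Luc} W. L\"uck, \emph{$L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory}, Springer, 2002.

\bibitem[McQ]{McQ} M. McQuillan, \emph{Diophantine approximations and foliations}, Publ. Math. IH\'ES 87 (1998).

\bibitem[Min]{Min} I. Mineyev, \emph{$\ell_1$-homology of combable groups and 3-manifold groups}, Internat. J. Algebra Comput. 12 (2002).

\bibitem[OAI]{OAI} OpenAI, \emph{The Singer conjecture in dimension four}, preprint (2026), github.com/openai/math.

\bibitem[Tak]{Tak} S. Takayama, \emph{Non-vanishing theorems on an algebraic variety with large fundamental group}, J. Algebraic Geom. 10 (2001).

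\bibitem[Wit]{Wit} E. Witten, \emph{Monopoles and four-manifolds}, Math. Res. Lett. 1 (1994).

\bibitem[Zhe]{Zhe} F. Zheng, \emph{First Pontrjagin form, rigidity and strong rigidity of nonpositively curved K\"ahler surface of general type}, Math. Z. 220 (1995).

\end{thebibliography}
\end{document}
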